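\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathrm{par}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\title[The sharp size of the singular set]{The sharp size of the singular set\\ in the parabolic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the singular set of the parabolic obstacle problem can be when the obstacle $\varphi$ satisfies $0<-\Delta\varphi\in C^{0,\alpha}$, with $0<\alpha\le 1$. We prove that it has locally finite parabolic Hausdorff measure in dimension $\min\{n-\alpha,\,2(n-1)/(1+\alpha)\}$, and that this dimension is attained. For $\alpha=1$ this turns the dimension bound $n-1$ of Mart\'inez and Ros-Oton into a measure bound. For every $\alpha<1$ and $n\geq 2$ it shows that the bound $n-1$ fails. The upper bound follows from a semiconcavity estimate for the melting time, and the examples are built by a fixed point argument.
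\end{abstract}

\maketitle

\section{Introduction}

We study solutions of the parabolic obstacle problem
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t u-\Delta u=-f(x)\chi_{\{u>0\}} &\text{in }\Omega\times(-T,T),\\
u\ge 0,\quad \partial_t u\ge 0 &\text{in }\Omega\times(-T,T),\\
\partial_t u>0 &\text{in }\{u>0\},
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is open and $f>0$. This is the equation for $u=v-\varphi$ when $v$ solves the obstacle problem for the heat equation with obstacle and initial datum $\varphi$, and $f=-\Delta\varphi$. It also describes melting ice, with temperature $\partial_tu$ and latent heat $f$. See \cite{Fri88,PSU12} for background.

Caffarelli \cite{Caf77} proved that the free boundary $\partial\{u>0\}$ is regular outside a closed set $\Sigma$ of singular points. At each fixed time, $\Sigma$ lies locally in a $C^1$ hypersurface \cite{Bla06,LM15}, and it can have dimension $n-1$. Its size in space-time is harder to control. For $f\equiv1$, Figalli, Ros-Oton and Serra \cite{FRS24} proved that $\dim_\pr(\Sigma)\le n-1$, where $\dim_\pr$ is the parabolic Hausdorff dimension. Colombo \cite{Col25} then obtained a finer description of $\Sigma$, again for $f\equiv 1$. Recently, Mart\'inez and Ros-Oton \cite{MR26} extended the bound $\dim_\pr(\Sigma)\le n-1$ to Lipschitz $f$. They expect Lipschitz regularity to be necessary for the almost cubic expansion on which their proof rests.

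The notions of regular and singular point make sense for every H\"older continuous $f$. Our goal is to find the optimal size of $\Sigma$ in this whole range. Set
\[
s(n,\alpha):=\min\Big\{n-\alpha,\ \frac{2(n-1)}{1+\alpha}\Big\}.
\]
Thus $s(2,\alpha)=\frac{2}{1+\alpha}$, $s(n,\alpha)=n-\alpha$ for $n\ge3$, and $s(n,1)=n-1$.

\begin{theorem}\label{thm:upper}
Let $\alpha\in(0,1]$, and let $u$ be a locally bounded solution of \eqref{eq:main} with $f\in C^{0,\alpha}_\loc(\Omega)$ and $f>0$. Then
\[
\cH^{s(n,\alpha)}_\pr(\Sigma\cap\mathcal K)<\infty\qquad\text{for every compact }\mathcal K\subset\Omega\times(-T,T).
\]
In particular, if $f$ is Lipschitz, then $\Sigma$ has locally finite $\cH^{n-1}_\pr$ measure. The last conclusion also holds if $f$ is only in the Zygmund class.
\end{theorem}

The exponent $s(n,1)=n-1$ is known to be optimal. So are all the others.

\begin{theorem}\label{thm:sharp}
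Let $n\ge2$ and $\alpha\in(0,1)$. There exist a ball $\Omega\subset\R^n$, a function $f\in C^{0,\alpha}(\overline\Omega)$ with $\frac12\le f\le\frac32$, and a bounded solution of \eqref{eq:main} such that
\[
\dim_\pr(\Sigma)=s(n,\alpha)>n-1.
\]
If $n\ge3$, this solution has singular points at every time of a nontrivial interval.
\end{theorem}

Hence the bound $\dim_\pr(\Sigma)\le n-1$ holds whenever $f\in C^{0,\alpha}_\loc$ for all $\alpha<1$, and no single exponent $\alpha<1$ suffices. We have not found the local finiteness of $\cH_\pr^{n-1}$ on $\Sigma$ stated even for $f\equiv1$, although in that case it is close to the results of \cite{Col25}.

We also estimate the set $\pi_t(\Sigma)$ of singular times.

\begin{corollary}\label{cor:times}
Let $n\geq2$ and let $u$ be as in Theorem \ref{thm:upper}. Then $\pi_t(\Sigma\cap\mathcal K)$ has finite $\cH^{(n-1)/(1+\alpha)}$ measure, and this measure is zero if $\alpha=1$. In particular, almost every time is free of singular points if $n=2$, or if $n=3$ and $f$ is Lipschitz.
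\end{corollary}

By Theorem \ref{thm:sharp}, the last statement fails in $\R^3$ for every $\alpha<1$. For $f\equiv1$, stronger bounds on the singular times are proved in \cite{FRS24,Col25}.

\subsection{The singular set}
A free boundary point $(x_0,t_0)$ is \emph{singular} if
\[
\frac{u(x_0+rx,t_0+r^2t)}{r^2}\longrightarrow p_{2,x_0,t_0}(x)\qquad\text{as }r\downarrow0,
\]
where $p_{2,x_0,t_0}$ is a nonnegative quadratic form with Laplacian $f(x_0)$. For the upper bounds we only need locally uniform convergence in $\{t\le 0\}$. In our examples it holds in all of $\R^{n+1}$.

For H\"older continuous $f>0$, the remaining free boundary points are \emph{regular}, and near them the free boundary is a parabolic $C^1$ hypersurface \cite[Theorems 1.2 and 1.7]{LM15}. The blow-ups in \cite{LM15} may contain a term $bt$ with $b\le0$, but here $\partial_tu\ge0$ forces $b=0$. Our proofs do not use this classification.

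\subsection{Ideas of the proof}
The arguments of \cite{FRS24,Col25,MR26} expand $u$ at each singular point by means of a frequency formula, and treat the strata of $\Sigma$ separately. We estimate instead the \emph{melting time} $\tau(x)$, at all free boundary points at once. Let $\Lambda^\alpha$ be the H\"older--Zygmund class (see Section \ref{sec:prelim}), and for small $r$ set
\[
\omega_\alpha(r):=
\begin{cases}
r^{1+\alpha}&\text{if }0<\alpha<1,\\
r^2\log(1/r)&\text{if }\alpha=1,\\
r^2&\text{if }1<\alpha<2.
\end{cases}
\]

\begin{theorem}\label{thm:semi}
Let $\alpha\in(0,2)$, and let $u$ be a locally bounded solution of \eqref{eq:main} with $0<f\in\Lambda^\alpha_\loc(\Omega)$. Every free boundary point has a neighborhood $B\times I$, with $B$ a ball, in which $\{u>0\}=\{t>\tau(x)\}$ for a Lipschitz function $\tau:B\to I$ satisfying
\begin{equation}\label{eq:semi}
\tau(x+h)+\tau(x-h)-2\tau(x)\le C\omega_\alpha(|h|)\qquad\text{whenever }x\pm h\in B.
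\end{equation}
Moreover, with $C$ independent of $x_0$,
\begin{equation}\label{eq:clean}
\tau(x)\le\tau(x_0)+C\omega_\alpha(|x-x_0|)\qquad\text{if }x,x_0\in B\text{ and }(x_0,\tau(x_0))\in\Sigma.
\end{equation}
\end{theorem}

For $f\equiv1$, the function $\tau$ was known to be Lipschitz \cite{Caf78}, and $C^1$ away from the top stratum of $\Sigma$ \cite{FRT25}. In that case a quadratic bound as in \eqref{eq:clean} is proved at each singular point in \cite{Col25}. See \cite{CKM26} for the hitting time of the Hele-Shaw flow.

Our starting point is the inequality $(D^2u)_-\le C\partial_tu$, proved for $f\equiv1$ in \cite[Section 3]{FRS24} with a barrier that goes back to Caffarelli. We prove a version of it for second differences in space-time directions, and this gives \eqref{eq:semi}. To allow rough $f$, we split $f$ into dyadic pieces. A piece of size $a$ that oscillates at scale $\rho$ is absorbed by a barrier of size $a\rho\,\partial_tu$. This needs the Hopf-type bound $\partial_tu\ge c\sqrt u$, which we obtain from the same barriers by a finite iteration.

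By \eqref{eq:clean}, the time coordinate behaves on $\Sigma$ like a $C^{1,\alpha}$ function of $n-1$ variables on its critical set. This explains the exponent $s(n,\alpha)$. For $\alpha=1$ we remove the logarithmic loss with a Morse--Sard type lemma.

For Theorem \ref{thm:sharp} we melt a thin slab of ice with wells at all scales, in the spirit of Whitney's counterexample \cite{Whi35}. Each well that melts through perturbs all the others. We therefore let $f$ depend on $u$, so as to flatten the bottom of each well at a prescribed time, and we apply Schauder's fixed point theorem.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains notation and basic estimates. In Section \ref{sec:comp} we build the barriers and prove the Hopf-type bound. Theorem \ref{thm:semi} is proved in Section \ref{sec:semi}. Section \ref{sec:cover} contains two covering results, and Section \ref{sec:example} the construction of the examples. Theorems \ref{thm:upper} and \ref{thm:sharp} and Corollary \ref{cor:times} are proved in Section \ref{sec:proofs}.

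\section{Notation and Preliminary Results}\label{sec:prelim}

\subsection{Notation and definitions}
We write $X=(x,t)$, $U_R:=B_R\times(-R,R)$, and
\[
\bH:=\Delta-\partial_t,\qquad Z:=x\cdot\nabla+2t\partial_t,\qquad \theta:=\partial_tu,\qquad \theta^\sigma(x,t):=\frac{u(x,t)-u(x,t-\sigma)}{\sigma}
\]
for $\sigma>0$. The measures $\cH^s_\pr$ and the dimension $\dim_\pr$ are those of the metric $|x-y|+|t-t'|^{1/2}$. The projection onto the time axis is $\pi_t$. Differences, in space or in space-time, are denoted by
\[
\delta_h^1g:=g(\cdot+h)-g,\qquad \delta^2_hg:=g(\cdot+h)+g(\cdot-h)-2g.
\]

For $\alpha\in(0,2)$, the class $\Lambda^\alpha(\R^n)$ consists of the bounded continuous functions with $|\delta_h^2f|\le C|h|^\alpha$. It equals $C^{0,\alpha}$ for $\alpha<1$ and $C^{1,\alpha-1}$ for $\alpha>1$. The class $\Lambda^1$ is the Zygmund class, and it contains $C^{0,1}$. A function is in $\Lambda^\alpha_\loc(\Omega)$ if it agrees near each point with a function in $\Lambda^\alpha(\R^n)$.

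Solutions of \eqref{eq:main} belong to $W^{2,1}_{p,\loc}$ for all $p<\infty$, so $u$ and $\nabla u$ are continuous. In $\{u>0\}$ the equation holds classically and $\theta$ is caloric.

The upper bounds are local. After a translation and a parabolic rescaling we may therefore assume, up to the end of Section \ref{sec:cover}, that $u$ solves \eqref{eq:main} in a neighborhood of $\overline{U_1}$, that $f\in\Lambda^\alpha(\R^n)$, and that $f\ge f_*>0$ in $B_1$. In these sections, constants may depend on $n$, $\alpha$, $f$, $u$ and on the radii $R,R'$, but not on points or increments.

\subsection{Preliminary results}
Set $\rho_j:=2^{-j}$.

\begin{lemma}\label{lem:LP}
There are $\varphi_j\in C^\infty(\R^n)$, $j\ge0$, with $f=\sum_j\Delta\varphi_j$ in $B_1$, such that for $i=1,2$ and $h\in\R^n$ the functions $\psi_j:=\delta_h^i\varphi_j$ satisfy
\begin{equation}\label{eq:pieces}
|\psi_j|\le a_j\rho_j^2\quad\text{and}\quad|\Delta\psi_j|\le a_j
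\end{equation}
with $a_j=C\min\{1,|h|/\rho_j\}^i\rho_j^\alpha$.
\end{lemma}

\begin{proof}
The Littlewood--Paley decomposition $f=\sum_{j\geq 0} f_j$ satisfies $\|f_j\|_\infty\le C\rho_j^\alpha$; see \cite[\S2.5.7]{Tri83}. For $j\ge1$ the spectrum of $f_j$ lies in $\{|\xi|\simeq2^j\}$. By Bernstein's inequalities, $\varphi_j:=\Delta^{-1}f_j$ satisfies $\|D^k\varphi_j\|_\infty\le C\rho_j^{2+\alpha-k}$ for $0\le k\le4$. For $j=0$ take any $\varphi_0\in C_c^\infty(\R^n)$ with $\Delta\varphi_0=f_0$ in $B_1$. Now \eqref{eq:pieces} follows from Taylor's formula.
\end{proof}

The next estimates are classical. We include the short proof.

\begin{lemma}\label{lem:basic}
The function $\theta^\sigma$ is continuous, nonnegative and subcaloric, and it vanishes on $\{u=0\}$. For each $R<1$,
\[
\theta\le C\quad\text{and}\quad|\nabla u|\le C\sqrt u\quad\text{in }U_R.
\]
Moreover, all second derivatives of $u$ in $(x,t)$ belong to $L^2(U_R)$.
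\end{lemma}

\begin{proof}
Let $E_\sigma:=\{(x,t):u(x,t)>0=u(x,t-\sigma)\}$. Then $\bH\theta^\sigma=\sigma^{-1}f\chi_{E_\sigma}\ge0$. Since $\theta^\sigma$ is bounded in $L^2_\loc$ uniformly in $\sigma$, it is locally uniformly bounded. So $\theta\le C$, and $0\le\Delta u(\cdot,t)\le C$ for every $t$. Harnack's inequality gives $\sup_{B_r(x)}u(\cdot,t)\le C(u(x,t)+r^2)$. The gradient estimate then gives $|\nabla u(x,t)|\le C(u(x,t)/r+r)$, and we take $r$ comparable to $\sqrt{u(x,t)}$.

By Caccioppoli's inequality, $\nabla\theta^\sigma$ is bounded in $L^2_\loc$. Almost everywhere on $E_\sigma$ we have $\partial_t\theta^\sigma=\theta/\sigma\ge0$. Hence $\partial_t\theta^\sigma\,\bH\theta^\sigma\ge0$ a.e., and for a cut-off function $\xi$,
\[
\int(\partial_t\theta^\sigma)^2\xi^2\le\int\partial_t\theta^\sigma\Delta\theta^\sigma\xi^2
=-2\int\xi\,\partial_t\theta^\sigma\,\nabla\xi\cdot\nabla\theta^\sigma+\int\xi\,\partial_t\xi\,|\nabla\theta^\sigma|^2 .
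\]
So $\partial_t\theta^\sigma$ is bounded in $L^2_\loc$ as well. Let $\sigma\downarrow0$.
\end{proof}

Let $G(x,t):=(4\pi|t|)^{-n/2}e^{|x|^2/4t}$ for $t<0$. As in \cite{FRS24,MR26}, put
\[
\langle v,w\rangle_r:=\int_{\{t=-r^2\}}v\cdot w\,G\,dx,\qquad H(r,w):=\langle w,w\rangle_r,\qquad D(r,w):=2r^2\langle\nabla w,\nabla w\rangle_r.
\]
If $w$ has compact support in $x$ and second derivatives in $L^2$, then $H$ and $D$ are locally absolutely continuous. For a.e.\ $r$ (see \cite[Lemmas 4.3 and 4.5]{FRS24}),
\begin{equation}\label{eq:HD}
\begin{gathered}
H'=\tfrac2r\langle w,Zw\rangle_r,\qquad D=\langle w,Zw\rangle_r-2r^2\langle w,\bH w\rangle_r,\\
D'=\tfrac2r\langle Zw,Zw\rangle_r-4r\langle Zw,\bH w\rangle_r.
\end{gathered}
\end{equation}

\section{Comparison with the time derivative}\label{sec:comp}

We begin with Caffarelli's localization of the maximum principle, in the form used in \cite[Section 3]{FRS24}.

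\begin{lemma}\label{lem:loc}
Let $0<R'<R<1$. There are $u_*,C_0>0$ such that the following holds. Let $W$ be continuous and supercaloric in $\{u>0\}\cap U_R$, with $\liminf W\ge0$ at each point of $\partial\{u>0\}\cap U_R$. Assume that, for some $\eps>0$,
\[
W\ge-\eps\ \text{ in }\{u>0\}\cap U_R,\qquad W\ge C_0\eps\ \text{ in }\{u\ge u_*\}\cap U_R.
\]
Then $W\ge\eps u/u_*$ in $\{u>0\}\cap U_{R'}$.
\end{lemma}

\begin{proof}
Let $R_1:=(R-R')/2$, $2u_*:=f_*R_1^2/(2n+1)$ and $C_0:=\|u\|_{L^\infty(U_1)}/u_*$. Given $(x_0,t_0)\in\{u>0\}\cap U_{R'}$, consider
\[
\Phi:=\frac{f_*}{2n+1}\big(|x-x_0|^2+t_0-t\big)-u\qquad\text{in }\mathscr C:=B_{R_1}(x_0)\times(t_0-R_1^2,t_0].
\]
It is supercaloric in $\{u>0\}$ and nonnegative on $\{u=0\}$. On the parabolic boundary of $\mathscr C$ we have $\Phi\ge2u_*-u$, and therefore $W+\eps\Phi/u_*\ge0$ at the points where $u>0$. By the maximum principle, $W+\eps\Phi/u_*\ge0$ in $\mathscr C\cap\{u>0\}$. Evaluate at $(x_0,t_0)$.
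\end{proof}

By \eqref{eq:main} and compactness,
\begin{equation}\label{eq:pos}
\theta\ge c>0\qquad\text{in }\{u\ge u_*\}\cap U_1.
\end{equation}
For $\gamma\in[0,1]$, consider the following property:
\begin{equation}\label{eq:hopf}
\text{for each $R<1$ there is $c>0$ with }\ \theta\ge c\,u^{(1+\gamma)/2}\ \text{ in }\{u>0\}\cap U_R.
\end{equation}
Lemma \ref{lem:loc} applied to $W=\theta$ shows that it holds for $\gamma=1$. The next lemma is our main tool.

\begin{lemma}\label{lem:barrier}
Assume \eqref{eq:hopf} for some $\gamma\in[0,1]$, and let $R',R,u_*$ be as in Lemma \ref{lem:loc}. Let $\psi_j\in C^2(\R^n)$ satisfy \eqref{eq:pieces}, where $a_j>0$ and $\sum a_j<\infty$. Let $\eps\ge\sum_ja_j\rho_j^{1-\gamma}$ and $s\ge0$. Suppose that $V\in C(U_R)$ satisfies
\begin{gather*}
\bH V\le\sum_j\Delta\psi_j\ \text{ in }\{u>0\},\qquad V\ge0\ \text{ on }\{u=0\},\\
V\ge-\eps\ \text{ in }U_R,\qquad V\ge s-\eps\ \text{ on }\{u\ge u_*\}.
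\end{gather*}
Then
\[
V\ge(cs-C\eps)\,\theta\qquad\text{in }\{u>0\}\cap U_{R'},
\]
where $c,C>0$ do not depend on $V$, $\psi_j$, $a_j$, $\eps$ or $s$.
\end{lemma}

\begin{proof}
Fix $j$ and drop the index. In $\{u>0\}\cap U_R$ define
\[
b^1:=C_1a\rho^{1-\gamma}\theta-\frac a{f_*}u,\qquad b^2:=a\rho^2-\psi.
\]
Both $b^1+\psi$ and $b^2+\psi$ are supercaloric, and $0\le b^2\le2a\rho^2$. Where $u\le\rho^2$, \eqref{eq:hopf} gives $\rho^{1-\gamma}\theta\ge cu$. So $b^1\ge3au$ there, if $C_1$ is large. In particular, $b^1>b^2$ on $\{u=\rho^2\}$. It follows that
\[
b:=\begin{cases}\min\{b^1,b^2\}&\text{in }\{0<u\le\rho^2\},\\ b^2&\text{in }\{u\ge\rho^2\}\end{cases}
\]
is continuous, and that $b+\psi$ is supercaloric. Moreover,
\[
0\le b\le2a\rho^2\qquad\text{and}\qquad b\le Ca\rho^{1-\gamma}\theta.
\]
For the last bound we use $b\le b^1$ in the first region, and $\theta\ge c\rho^{1+\gamma}$ in the second.

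The series $\sum b_j$ and $\sum\psi_j$ converge uniformly. Hence $V+\sum b_j$ is supercaloric in $\{u>0\}\cap U_R$, and $0\le\sum b_j\le C\eps\theta$. Let $C_2$ be a bound for $\theta^\sigma$ in $U_R$, valid for all small $\sigma$, and set
\[
W:=V+\sum_jb_j+C_3\eps\theta-c_1s\,\theta^\sigma,\qquad\eps':=\eps+c_1C_2s.
\]
By Lemma \ref{lem:basic}, $W$ is supercaloric, has nonnegative lower limit at the free boundary, and satisfies $W\ge-\eps'$. On $\{u\ge u_*\}$, \eqref{eq:pos} gives $W\ge s+cC_3\eps-\eps'$. This is at least $C_0\eps'$ if $c_1$ is small and $C_3$ is large. By Lemma \ref{lem:loc}, $W\ge0$ in $\{u>0\}\cap U_{R'}$. Let $\sigma\downarrow0$.
\end{proof}

\begin{proposition}\label{prop:hopf}
Property \eqref{eq:hopf} holds for $\gamma=0$.
\end{proposition}

\begin{proof}
We show that if it holds for $\gamma$, then it holds for $\gamma':=\max\{\gamma-\alpha/2,0\}$. Starting from $\gamma=1$, finitely many steps give the result.

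For small $h\in\R^n$ let $V:=u(x+h,t)-u(x,t)$. Then $V\ge0$ on $\{u=0\}$ and $V\ge-C|h|$ everywhere. In $\{u>0\}$ we have $\bH V\le\delta^1_hf$, because $\bH u\le f$ everywhere. With $a_j$ as in Lemma \ref{lem:LP} for $i=1$,
\[
\sum_ja_j\rho_j^{1-\gamma}=C\sum_j\min\{\rho_j,|h|\}\rho_j^{\alpha-\gamma}\le C|h|^{1-\gamma'}\sum_j\rho_j^{\alpha-\gamma+\gamma'}\le C|h|^{1-\gamma'}.
\]
Lemma \ref{lem:barrier} with $s=0$ gives, for every $R'<1$,
\begin{equation}\label{eq:first}
u(y,t)-u(y+h,t)\le C|h|^{1-\gamma'}\theta(y,t)\qquad\text{in }\{u>0\}\cap U_{R'}.
\end{equation}

Now let $R<R'$, $(x,t)\in U_R$ and $u(x,t)=\varrho^2>0$. By Lemma \ref{lem:basic} there is a small $c_2>0$ such that, for $r:=c_2\varrho$, the cylinder $B_{2r}(x)\times(t-4r^2,t]$ lies in $\{u>0\}\cap U_{R'}$. Let $t':=t-r^2$. Since $\Delta u(\cdot,t')\ge f_*$ in $B_r(x)$, there is $y\in\partial B_r(x)$ with
\[
u(y,t')-u(x,t')\ge f_*r^2/(2n).
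\]
By \eqref{eq:first}, $\theta(y,t')\ge c\varrho^{1+\gamma'}$. The parabolic Harnack inequality then yields $\theta(x,t)\ge c\varrho^{1+\gamma'}$.
\end{proof}

\section{Semiconcavity of the melting time}\label{sec:semi}

From now on we apply Lemma \ref{lem:barrier} with $\gamma=0$, $R'=\frac12$ and $R=\frac34$. By \eqref{eq:pos} and monotonicity in time, for small $s>0$,
\begin{equation}\label{eq:gain}
u(x,t+s)-u(x,t)\ge cs\qquad\text{on }\{u\ge u_*\}\cap U_{3/4}.
\end{equation}

\begin{proposition}\label{prop:diff}
There is $L>0$ such that, for all $X\in U_{1/2}$ and all small $Y=(h,\sigma)\in\R^n\times\R$,
\begin{align}
u\big(X+(h,L|h|)\big)&\ge u(X),\label{eq:cone}\\
u\big(X+Y+(0,s)\big)+u\big(X-Y+(0,s)\big)&\ge2u(X),\qquad s:=L\omega_\alpha(|Y|).\label{eq:conv}
\end{align}
\end{proposition}

\begin{proof}
Both inequalities are trivial where $u(X)=0$.

For \eqref{eq:cone}, let $V(X):=u(X+(h,L|h|))-u(X)$. Then $\bH V\le\delta_h^1f$ in $\{u>0\}$, and $\sum a_j\rho_j\le C|h|$ for the corresponding $a_j$. Also $V\ge-C|h|$ in $U_{3/4}$, and $V\ge cL|h|-C|h|$ on $\{u\ge u_*\}$ by \eqref{eq:gain}. Lemma \ref{lem:barrier} gives $V\ge(cL-C)|h|\theta$, which is nonnegative for $L$ large.

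For \eqref{eq:conv}, let $\psi_j$ and $a_j$ be as in Lemma \ref{lem:LP} with $i=2$. Then
\[
\sum_ja_j\rho_j^2\le C|h|^2,\qquad\sum_ja_j\rho_j=C\sum_j\min\{\rho_j,|h|\}^2\rho_j^{\alpha-1}\le C\omega_\alpha(|h|).
\]
We first claim that
\begin{equation}\label{eq:apriori}
\delta_Y^2u\ge-C|Y|^2\qquad\text{in }U_{7/8}.
\end{equation}
Let $\psi:=\sum\psi_j$, so that $\|\psi\|_\infty\le C|Y|^2$. The function $\delta_Y^2u-\psi$ is supercaloric in $\{u>0\}$, and $\delta_Y^2u\ge0$ on $\{u=0\}$. Hence $(\psi-\|\psi\|_\infty-\delta_Y^2u)_+$ is subcaloric in $U_{15/16}$. By Lemma \ref{lem:basic}, its $L^2$ norm there is at most $C|Y|^2$. The local maximum principle gives \eqref{eq:apriori}.

Now let $V$ be the left side of \eqref{eq:conv} minus the right side, that is,
\[
V(X)=\delta_Y^2u\big(X+(0,s)\big)+2\big[u\big(X+(0,s)\big)-u(X)\big].
\]
We have $V\ge0$ on $\{u=0\}$ and $\bH V\le\delta_h^2f$ in $\{u>0\}$. By \eqref{eq:apriori} and \eqref{eq:gain}, $V\ge-C|Y|^2$ in $U_{3/4}$, and $V\ge cs-C|Y|^2$ on $\{u\ge u_*\}$. Lemma \ref{lem:barrier} with $\eps=C\omega_\alpha(|Y|)$ gives $V\ge(cL-C)\omega_\alpha(|Y|)\theta$, which is nonnegative for $L$ large.
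\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Let the free boundary point be the origin. By \eqref{eq:cone}, $u(x,-L|x|)=0$ for small $x$. Applying \eqref{eq:cone} at points of $\{u>0\}$ that tend to the origin, we also get $u(x,t)>0$ for $t>L|x|$. So $\tau(x):=\sup\{t:u(x,t)=0\}$ is well defined in a small ball $B$, and $\{u>0\}=\{t>\tau(x)\}$ over $B$. By \eqref{eq:cone}, $\tau$ is $L$-Lipschitz.

Given $x\pm h\in B$, write $\tau(x\pm h)=t\pm\sigma$. Then $Y:=(h,\sigma)$ satisfies $|Y|\le C|h|$. At the point $X:=(x,t-s)$ the left side of \eqref{eq:conv} vanishes. Hence $\tau(x)\ge t-s$, which is \eqref{eq:semi}.

Finally, let $(x_0,t_0)$ be singular, and put $g(h):=\tau(x_0+h)-t_0$. By \eqref{eq:semi}, $g(h)\le2g(h/2)+C\omega_\alpha(|h|/2)$. Iterating,
\[
g(h)\le2^kg(2^{-k}h)+C\sum_{j\ge1}2^j\omega_\alpha(2^{-j}|h|)\le2^kg(2^{-k}h)+C\omega_\alpha(|h|).
\]
Suppose that $2^kg(2^{-k}h)\ge c>0$ for infinitely many $k$. For these $k$, the function $u(\cdot,t_0)$ vanishes on the ball of center $x_0+2^{-k}h$ and radius $c2^{-k}/L$. Then $p_{2,x_0,t_0}$ vanishes on a ball, which is impossible. So $\limsup_k2^kg(2^{-k}h)\le0$, and \eqref{eq:clean} follows.
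\end{proof}

\section{Two covering results}\label{sec:cover}

The first result says that the spatial projection of $\Sigma$ lies locally in a Lipschitz graph. It is essentially contained in \cite[Theorem 1.9]{LM15}. We derive the form that we need from the formulas of Weiss and Monneau \cite{Wei99,Mon03,Bla06}, following the computations in \cite[Section 3]{MR26}.

\begin{proposition}\label{prop:graph}
Let $X_0=(x_0,t_0)\in\overline\Sigma\cap U_{1/4}$. There is a unit vector $e$ such that any two singular points $(x_1,t_1)$, $(x_2,t_2)$ close enough to $X_0$ satisfy
\[
|(x_2-x_1)\cdot e|\le\tfrac12|x_2-x_1|.
\]
\end{proposition}

\begin{proof}
Let $\beta:=\min\{\alpha,\frac12\}$, and fix $\zeta\in C_c^\infty(B_{1/2})$ with $\zeta=1$ in $B_{1/4}$. Let $\cP(x_1)$ be the set of nonnegative quadratic forms with Laplacian $f(x_1)$. For $X_1\in\overline\Sigma\cap U_{1/4}$ and $p\in\cP(x_1)$ set
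\[
v:=u(X_1+\cdot),\quad w:=\zeta(v-p),\quad M(r):=\frac{H(r,w)}{r^4},\quad W(r):=\frac{D(r,w)-2H(r,w)}{r^4}.
\]
By \eqref{eq:HD},
\[
W'\ge\frac4{r^3}\langle2w-Zw,\bH w\rangle_r,\qquad M'=\frac2rW+\frac4{r^3}\langle w,\bH w\rangle_r.
\]
Write $\tilde f:=f(x_1+\cdot)-f(x_1)$. Almost everywhere in $\{|x|<\frac14\}$,
\[
(2w-Zw)\bH w=(2v-Zv)\tilde f,\qquad w\bH w=(v-p)\tilde f\chi_{\{v>0\}}+f(x_1)p\chi_{\{v=0\}}.
\]
Lemma \ref{lem:basic} gives $v+|Zv|\le C(|x|^2+|t|)$, and $|\tilde f|\le C|x|^\beta$. The region $\{|x|\ge\frac14\}$ contributes exponentially small errors. Thus $M$ is bounded and $W'\ge-Cr^{\beta-1}$.

If $X_1$ is singular, then $W(0^+)=0$, since $D=2H$ for the harmonic quadratic form $p_{2,x_1,t_1}-p$. Hence $W(r)\ge-Cr^\beta$. By continuity in $(X_1,p)$, this inequality also holds for $X_1\in\overline\Sigma$. Therefore
\begin{equation}\label{eq:monneau}
M'(r)\ge-Cr^{\beta-1}+\frac{4f(x_1)}{r^3}\int_{B_{1/4}\cap\{v(\cdot,-r^2)=0\}}p\,G(\cdot,-r^2)\,dx.
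\end{equation}

Take first $X_1=X_0$ and $p=f(x_0)|x|^2/(2n)$. Since $M$ is bounded, the last term in \eqref{eq:monneau} is integrable near $r=0$. So the contact sets of $r^{-2}u(x_0+rx,t_0+r^2t)$ tend to zero in measure on compact subsets of $\{t<0\}$. A subsequence of these rescalings converges to a function $u_0$ with $\bH u_0=f(x_0)$ and $0\le u_0\le C(|x|^2+|t|)$ in $\{t<0\}$. By Liouville's theorem, $u_0=p_0(x)+bt$ for a quadratic form $p_0$. As $u_0\ge0$ and $\partial_tu_0\ge0$, we get $b=0$ and $p_0\in\cP(x_0)$. Hence $\liminf_{r\downarrow0}M(r)=0$ for the pair $(X_0,p_0)$. Choose $e$ with $p_0(x)\ge f(x_0)(x\cdot e)^2/(2n)$.

Given $\eta>0$, choose $r_1$ such that $M(r_1)+Cr_1^\beta/\beta<\eta$ for $(X_0,p_0)$. The same inequality holds for $X_1$ near $X_0$ and $p:=p_0f(x_1)/f(x_0)$. By \eqref{eq:monneau}, $M(r)\le\eta$ for such pairs and all $r\le r_1$. The functions
\[
y\mapsto r^{-2}u(x_1+ry,t_1-r^2)-p(y)
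\]
are uniformly Lipschitz in $B_2$. So they are as small as we wish on $\overline{B_1}$, once $\eta$ is small.

Now take two singular points near $X_0$, with $t_2\ge t_1$ and $r:=|x_2-x_1|>0$. By monotonicity in time, $u(x_2,t_1-r^2)=0$. So $p((x_2-x_1)/r)$ is small, which proves the claim.
\end{proof}

The second result handles the case $\alpha=1$. It is related to the endpoint Morse--Sard theorems of Bates \cite{Bat93} and Norton \cite{Nor94}. The duality argument in its proof is the one of Fefferman and Stein \cite{FS71} for the Marcinkiewicz integral.

\begin{lemma}\label{lem:sard}
Let $d\ge1$, let $E\subset\R^d$ be compact with diameter at most $\frac14$, and let $g:E\to\R$ satisfy $|g(x)-g(y)|\le C\omega_1(|x-y|)$. Then
\[
\cH^d_\pr\big(\{(x,g(x)):x\in E\}\big)<\infty\qquad\text{and}\qquad\cH^{d/2}(g(E))=0.
\]
\end{lemma}

\begin{proof}
Let $\delta:=\dist(\cdot,E)$. The Whitney extension of $g$ (see \cite[Chapter VI]{Ste70}) is a $C^1$ function $\Gamma$ with $|\nabla\Gamma|\le C\delta\log(e/\delta)$ in $\{\delta\le1\}$. For $x\in E$ and $j,k\ge1$, put $s_j:=2^j\delta$ and
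\[
L_j(x):=\fint_{B_{\rho_j}(x)}s_j^{1/2}\le1,\qquad A_k(x):=4^k\fint_{B_{\rho_k}(x)}|\Gamma-g(x)|.
\]

\emph{Step 1: a bound for $A_k$.} Since $\delta$ is $1$-Lipschitz, $\sup_{B_{\rho_j}(x)}s_j\le CL_j^{2/(2d+1)}$. On the same ball, $|\nabla\Gamma|\le Cj2^{-j}s_j^{3/4}$. Hence
\[
\fint_{B_{\rho_j}(x)}|\nabla\Gamma|\le Cj2^{-j}L_j^q,\qquad q:=1+\frac1{4d+2}.
\]
Summing Poincar\'e's inequality over the balls $B_{\rho_j}(x)$, $j\ge k$, we get
\begin{equation}\label{eq:Ak}
A_k\le C\sum_{j\ge k}j4^{k-j}L_j^q\le Ck\Big(\sum_{j\ge k}2^{(k-j)/2}L_j\Big)^q.
\end{equation}

\emph{Step 2: points where $\liminf_kA_k>0$.} These form the union of the sets
\[
F_m:=\{x\in E:A_k(x)\ge1/m\text{ for all }k\ge m\}.
\]
On $F_m$, the last sum in \eqref{eq:Ak} is at least $c_mk^{-1/q}$ for $k\ge m$. Adding over $m\le k\le N$ and using $L_j\le1$, we find
\begin{equation}\label{eq:sumL}
\sum_{j\le N}L_j\ge c_mN^{1-1/q}\qquad\text{on $F_m$, for all large $N$.}
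\end{equation}
Define
\[
I(z):=\sum_{j\ge1}\fint_{B_{2\rho_j}(z)}s_j^{1/2}\chi_{\{s_j\le1\}},\qquad z\in\R^d.
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $\phi\ge0$ and $1<p<\infty$,
\[
\int I\phi\le\int\sum_js_j^{1/2}\chi_{\{s_j\le1\}}\,\mathcal M\phi\le C\int_{\{\delta\le1\}}\mathcal M\phi\le C_p\|\phi\|_{L^{p'}}.
\]
Thus $I\in L^p$ for all such $p$. By \eqref{eq:sumL}, $I\ge c_mN^{1-1/q}$ on the $2^{-N}$-neighborhood of $F_m$. Taking $p$ large, this neighborhood has measure at most $C_mN^{-2}$.

So $F_m$ is covered by $C_mN^{-2}2^{Nd}$ balls of radius $2^{1-N}$. On each of them, $g$ oscillates by at most $CN4^{-N}$. The graph of $g$ over $F_m$ is therefore covered by $C_mN^{-1}2^{Nd}$ sets of parabolic diameter $C2^{-N}$. It is $\cH^d_\pr$-null, and hence $g(F_m)$ is $\cH^{d/2}$-null.

\emph{Step 3: the set $E'$ where $\liminf_kA_k=0$.} For $x\in E'$ and $\eta>0$ there are arbitrarily small $r$ with
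\[
\big|\{y\in B_r(x):|\Gamma(y)-g(x)|\le\eta r^2\}\big|\ge\tfrac12|B_r|.
\]
Let $\nu$ be the image of Lebesgue measure on $\{\delta<1\}$ under $y\mapsto(y,\Gamma(y))$. Taking $\eta=1$, each point of the graph over $E'$ is the center of arbitrarily small parabolic balls of radius $2r$ and $\nu$-measure at least $cr^d$. Since $\nu$ is finite, the $5r$-covering lemma shows that this graph has finite $\cH^d_\pr$ measure.

Likewise, each point of $g(E')$ is the center of arbitrarily short intervals $J$ with $\nu(\R^d\times J)\ge c(|J|/\eta)^{d/2}$. Hence $\cH^{d/2}(g(E'))\le C\eta^{d/2}$. Let $\eta\downarrow0$.
\end{proof}

\section{A solution with a large singular set}\label{sec:example}

In this section $n\ge2$ and $\alpha\in(0,1)$. The constants $c,C,C_1,C_2$ depend only on $n$, and $C_\lambda$ depends also on the parameter $\lambda$ chosen below.

We write $x=(x',x_n)$ and $\Pi:=\{x_n=0\}$. Barriers are described in $\{x_n\ge0\}$ and extended evenly. On $\Pi$, the symbol $\partial_n$ denotes the derivative from above. The even extension of a function $v$ adds $2\partial_nv\,\cH^{n-1}|_\Pi$ to its Laplacian.

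\subsection{Auxiliary functions}
Fix a smooth function $\Pi\to[0,1]$ that equals $1$ on $\Pi\cap\overline{B_1}$ and is supported in $B_2$. Let $P$ be its Poisson extension to $\{x_n\ge0\}$. Then $0\le P\le1$ and $|\nabla P|\le C$. By Hopf's lemma, $\partial_nP\le-c$ on $\Pi\cap\overline{B_1}$. For $|x|\ge3$ we have $P\le1-c$ and $P\le Cx_n|x|^{-n}$.

For $z\in\Pi$ and $R>0$ set $\Xi_{z,R}(x):=c^{-1}\big(1-P(3(x-z)/R)\big)$. This function is harmonic in $\{x_n>0\}$, and
\begin{equation}\label{eq:Xi}
\begin{gathered}
0\le\Xi_{z,R}\le C,\qquad|\nabla\Xi_{z,R}|\le C/R,\qquad\Xi_{z,R}\ge1\ \text{ on }\partial B_R(z),\\
\Xi_{z,R}\le Cx_n/R\quad\text{if }|x'-z'|\le R/3.
\end{gathered}
\end{equation}

Let $\cZ\subset\Pi$ be a finite set whose points are at least $4\rho$ apart, and let $\ell/\rho$ be smaller than a dimensional constant. Set
\[
\Psi_\ell(x):=\sum_{z\in\cZ}\ell\,P\big((x-z)/\ell\big)\ge0.
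\]
The terms with $|x-z|\ge\rho$ add up to at most $C(\ell/\rho)^nx_n$, and there is at most one other term. Therefore
\begin{equation}\label{eq:Psi}
\begin{gathered}
\partial_n\Psi_\ell\le C\ \text{ on }\Pi,\qquad\partial_n\Psi_\ell\le-c\ \text{ on }\Pi\cap\overline{B_\ell(z)}\ \text{ for }z\in\cZ,\\
\Psi_\ell\le\ell+Cx_n,\qquad\Psi_\ell\le Cx_n\ \text{ if }\dist((x',0),\cZ)\ge2\ell,\\
\Psi_\ell\le C(\ell/\rho)^nx_n\ \text{ if }\dist(x,\cZ)\ge\rho.
\end{gathered}
\end{equation}

\subsection{Parameters and cells}
We choose, in this order, $\eps$ small, $\lambda$ small, $K$ large, $M$ large, and $r_0$ small. Each may depend on $n$, $\alpha$ and the previous ones. For $k\ge0$ define
\begin{gather*}
M_k:=M+k,\qquad r_{k+1}:=r_k/M_k,\qquad h_k:=r_k^{1+\alpha},\qquad\eta_k:=2h_{k-1}^2,\qquad\kappa_k:=K^{k+1},\\
m_k:=\lceil KM_{k+1}^{1+\alpha}\rceil,\qquad T_0:=\lambda h_1/\kappa_0,\qquad T_{k+1}:=T_k/m_k,
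\end{gather*}
with $h_{-1}:=h_0$. Since $r_k$ decays factorially,
\begin{equation}\label{eq:small}
\sup_k\kappa_kM_k^pr_k^\gamma\to0\quad\text{as }r_0\downarrow0,\qquad\text{for any fixed }p,\gamma>0.
\end{equation}
By the definition of $m_k$ and by \eqref{eq:small}, for all $k$,
\begin{equation}\label{eq:par}
\kappa_kT_k\le\lambda h_{k+1},\qquad\eta_k/r_k+\kappa_kr_k^2\le\lambda h_{k+1}.
\end{equation}
The second inequality is where we use $0<\alpha<1$. Also, as $k\to\infty$,
\begin{equation}\label{eq:asym}
M_k=r_k^{o(1)},\qquad T_k=r_k^{1+\alpha+o(1)}.
\end{equation}

We now build a tree of \emph{cells}. A cell $Q$ of generation $k$ has a center $x_Q\in\Pi$, a ball $B_Q:=B_{r_k}(x_Q)$ and a time $t_Q$. The root has center $0$ and time $-h_0$. A cell $Q$ of generation $k$ has $N_k$ children $Q'$, where
\[
c(\lambda M_k)^{n-1}\le N_k\le C(\lambda M_k)^{n-1}.
\]
Their centers lie in $\Pi\cap B_{\lambda r_k/4}(x_Q)$ and are at least $4r_{k+1}$ apart. In particular, $\overline{B_{Q'}}\subset B_{\lambda r_k/2}(x_Q)$. Their times belong to
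\[
\{t_Q+iT_{k+1}:\ i=0,\dots,m_k-1\}.
\]
If $n=2$, then $N_k\le m_k$ for $M$ large, and we give the children distinct times. If $n\ge3$, then $n-1>1+\alpha$. For $M$ large we can then take $N_k$ to be a multiple of $m_k$, and we use each time equally often.

\subsection{The fixed point}
Let $f\in C^{0,\alpha}(\overline{B_{r_0}})$ be even in $x_n$, with $|f-1|\le\frac12$. Let $u_f\ge0$ be the solution of $\bH u=f\chi_{\{u>0\}}$ in $B_{r_0}\times(-r_0,r_0)$ that equals $\frac12(|x_n|+t)_+^2$ on the parabolic boundary; see \cite[Chapter 1]{Fri88}. It vanishes at $t=-r_0$, and we extend it by zero to earlier times. By the comparison principle, $u_f$ is even in $x_n$, depends continuously on $f$ in the uniform norm, and satisfies
\begin{equation}\label{eq:root}
0\le\partial_tu_f\le2r_0.
\end{equation}
Moreover, $\partial_tu_f>0$ in $\{u_f>0\}$. Indeed, suppose that $\partial_tu_f(x,t)=0<u_f(x,t)$. By the strong maximum principle, $u_f(x,\cdot)$ stays constant backwards in time as long as it is positive. This contradicts $u_f(x,-r_0)=0$. So $u_f$ solves \eqref{eq:main}.

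Let $Q$ be a cell of generation $k$. Let $e_Q$ be the harmonic function in $B_Q$, odd in $x_n$, whose values on the upper hemisphere are those of
\[
u_f(\cdot,t_Q)-\tfrac12x_n^2+h_kx_n\qquad\text{truncated to }[-\eps h_kx_n,\ \eps h_kx_n].
\]
By the maximum principle, $|e_Q|\le\eps h_k|x_n|$ in $B_Q$. Fix a radial function $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi=1$ in $B_{1/2}$, and set
\[
\chi_Q(x):=\chi\Big(\frac{x-x_Q}{\lambda r_k}\Big),\qquad\psi_Q:=\chi_Q\big((h_k-h_{k+1})x_n-e_Q\big).
\]
Then $0\le\psi_Q\le(1+\eps)h_kx_n$ for $x_n\ge0$, and $|D^i\psi_Q|\le C_\lambda h_kr_k^{1-i}$ for $i\le3$. Define
\[
\mathcal Tf(x):=1+\sum_Q(\Delta\psi_Q)(x',|x_n|).
\]
The term of $Q$ is supported in the annulus $\{\lambda r_k/2\le|x-x_Q|\le\lambda r_k\}$, and these annuli are pairwise disjoint. It is bounded by $C_\lambda r_k^\alpha$ and has Lipschitz constant at most $C_\lambda r_k^{\alpha-1}$. Hence $[\mathcal Tf]_{C^{0,\alpha}}\le C_\lambda$ and $|\mathcal Tf-1|\le C_\lambda r_0^\alpha\le\frac12$.

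The even functions with these two bounds form a compact convex subset of $C(\overline{B_{r_0}})$. The map $\mathcal T$ sends this set into itself. It is continuous, because each term is continuous in $f$ and the series converges uniformly in $x$ and $f$. By Schauder's theorem, $\mathcal T$ has a fixed point $f$. We put $u:=u_f$.

\subsection{Estimates in each cell}

\begin{proposition}\label{prop:cells}
For every cell $Q$ of generation $k$:
\begin{enumerate}
\item[(a)] $\big|u(\cdot,t_Q)-\frac12x_n^2+h_k|x_n|\big|\le\eps h_k|x_n|+\eta_k$ on $\partial B_Q$;
\item[(b)] for $x\in\overline{B_Q}$, the function $u(x,\cdot)$ is $\kappa_kr_k$-Lipschitz on $(-\infty,t_Q+2T_k]$;
\item[(c)] $|u-\frac12x_n^2|\le Cr_k^{2+\alpha}$ in $B_Q\times[t_Q,t_Q+2T_k]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the root, (a) follows from the boundary condition and (b) from \eqref{eq:root}. We assume (a) and (b) for $Q$. We prove (c) for $Q$, and (a) and (b) for its children. Write
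\[
r:=r_k,\quad\rho:=r_{k+1},\quad\ell:=\lambda\rho,\quad h:=h_k,\quad h':=h_{k+1},\quad\kappa:=\kappa_k,\quad\Xi:=\Xi_{x_Q,r},
\]
and let $\cZ$ be the set of centers of the children.

We use repeatedly the following comparison. Suppose that $v\ge0$ is continuous, $\Delta v\le f$ in a ball, and $u(\cdot,t)\le v$ on its boundary. Then $u(\cdot,t)\le v$ in the ball. Indeed, $u(\cdot,t)-v$ is subharmonic where it is positive, because $\theta\ge0$.

\emph{Step 1: the model solution.} In the upper half of $B_Q$ define
\[
V:=-hx_n+e_Q+\psi_Q+\sum\psi_{\tilde Q}=(1-\chi_Q)(-hx_n+e_Q)-\chi_Qh'x_n+\sum\psi_{\tilde Q},
\]
where the sum runs over all strict descendants $\tilde Q$ of $Q$. This sum converges in $C^1$ and is supported in $\bigcup_{z\in\cZ}B_\ell(z)$. For $M$ large it lies between $0$ and $(1+2\eps)h'x_n$.

The only annuli that meet $B_Q$ are those of $Q$ and its descendants. Since $f=\mathcal Tf$, we have $\Delta V=f-1$ in the upper half of $B_Q$. Also, $V=0$ on $\Pi$, and
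\begin{equation}\label{eq:V}
\begin{gathered}
-2hx_n\le V\le2\eps h'x_n,\qquad V\le-h'x_n\ \text{ outside }\textstyle\bigcup_{z\in\cZ}B_\ell(z),\\
V=-h'x_n\ \text{ on }\partial B_{Q'}\text{ for each child }Q'.
\end{gathered}
\end{equation}
By (a), the truncation in the definition of $e_Q$ changes the boundary values by at most $\eta_k$. Together with (b) and \eqref{eq:par}, this gives, for $t\in[t_Q,t_Q+2T_k]$,
\begin{equation}\label{eq:bdry}
\big|u(\cdot,t)-\tfrac12x_n^2-V\big|\le\eta_k+2\kappa rT_k\le3\lambda h'r\qquad\text{on }\partial B_Q.
\end{equation}

\emph{Step 2: bounds from below and from above.} Fix $t\in[t_Q,t_Q+2T_k]$. By (b), $\Delta u(\cdot,t)\le f+\kappa r$ in $B_Q$. So the function
\[
u(\cdot,t)-\tfrac12x_n^2-V+3\lambda h'r\,\Xi+\tfrac12\kappa r\,x_n(r-x_n)
\]
is superharmonic in the upper half of $B_Q$. It is nonnegative on the boundary, by \eqref{eq:bdry} and because $u\ge0$ on $\Pi$. Using \eqref{eq:par}, we conclude that
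\begin{equation}\label{eq:lower}
u(\cdot,t)\ge\tfrac12x_n^2+V-3\lambda h'r\,\Xi-\lambda h'x_n.
\end{equation}

Next we claim that, for a suitable $C_1$,
\begin{equation}\label{eq:upperbd}
u(\cdot,t)\le\bar u:=\tfrac12x_n^2+V+3\lambda h'r\,\Xi+C_1\eps h'\Psi_\ell+2h^2\qquad\text{in }B_Q.
\end{equation}
We have $\bar u\ge\frac12(x_n-2h)^2\ge0$, and $\bar u\ge u(\cdot,t)$ on $\partial B_Q$ by \eqref{eq:bdry}. Off $\Pi$ we have $\Delta\bar u=f$. It remains to check that $\partial_n\bar u\le0$ on $\Pi$. By \eqref{eq:Xi}, \eqref{eq:Psi} and \eqref{eq:V},
\[
\partial_n\bar u\le
\begin{cases}
(2\eps+C\lambda-cC_1\eps)h'&\text{on }\Pi\cap\bigcup_{z\in\cZ}\overline{B_\ell(z)},\\
(-1+C\lambda+CC_1\eps)h'&\text{on the rest of }\Pi\cap B_Q.
\end{cases}
\]
Take $C_1:=3/c$, then $\eps$ with $CC_1\eps\le\frac14$, and then $\lambda$ with $C\lambda\le\eps\le\frac14$. Both bounds are now nonpositive, and \eqref{eq:upperbd} follows.

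The inequalities \eqref{eq:lower} and \eqref{eq:upperbd} give (c). On the sphere $\partial B_{Q'}$ of a child we have $V=-h'x_n$, $r\Xi\le Cx_n$ and $\Psi_\ell\le C\lambda^nx_n$. So there
\[
\big|u(\cdot,t)-\tfrac12x_n^2+h'x_n\big|\le C\lambda h'x_n+2h^2\le\eps h'x_n+\eta_{k+1}.
\]
Taking $t=t_{Q'}$ proves (a) for $Q'$.

\emph{Step 3: the ice between the children has not melted.} We claim that
\begin{equation}\label{eq:ice}
u(y,t)=0\quad\text{if }y\in\Pi\cap\overline{B_{r/4}(x_Q)},\ \ \dist(y,\cZ)\ge3\ell,\ \ t\le t_Q+2T_k.
\end{equation}
By monotonicity we may take $t=t_Q+2T_k$. Let $A:=r^{\alpha/2}$ and $\varrho:=h'/(2(n+1)A)$. By \eqref{eq:small}, for $r_0$ small,
\[
\varrho\le\ell,\qquad2nA\le1,\qquad A\varrho^2\ge2h^2,\qquad f\ge1-C_\lambda r^\alpha\ge1-2A\ \text{ in }B_Q.
\]
In $B_\varrho(y)$ we have $V\le-h'x_n$, $r\Xi\le Cx_n$ and $\Psi_\ell\le Cx_n$. So \eqref{eq:upperbd} gives
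\[
u(\cdot,t)\le\tfrac12x_n^2-\tfrac12h'|x_n|+2h^2\qquad\text{in }\overline{B_\varrho(y)}.
\]
We use a standard barrier from the thin obstacle problem,
\[
v:=\tfrac12x_n^2+A\big(|x'-y'|^2-nx_n^2\big).
\]
It satisfies $v\ge0$ and $\Delta v=1-2A\le f$. On $\partial B_\varrho(y)$,
\[
v=\tfrac12x_n^2+A\varrho^2-(n+1)Ax_n^2\ge\tfrac12x_n^2+2h^2-\tfrac12h'|x_n|\ge u(\cdot,t).
\]
Hence $u(y,t)\le v(y)=0$.

\emph{Step 4: the time derivative.} Let $O$ be the open set obtained from $B_{r/4}(x_Q)$ by removing the points $y\in\Pi$ with $\dist(y,\cZ)\ge3\ell$. Set
\[
b:=\kappa\big(r\,\Xi_{x_Q,r/4}+C_2\Psi_{3\ell}\big).
\]
For $C_2$ large, \eqref{eq:Xi} and \eqref{eq:Psi} give $\partial_nb\le0$ on $\Pi\cap O$. So $b$ is superharmonic in $O$. It is nonnegative, and $b\ge\kappa r$ on $\partial B_{r/4}(x_Q)$.

For $\sigma>0$ and $t\le t_Q+2T_k$, the subcaloric function $\theta^\sigma$ is at most $\kappa r$, by (b). It vanishes on the removed set, by \eqref{eq:ice}, and also at $t=-r_0$. Hence $\theta^\sigma\le b$ for these times. On $\overline{B_{Q'}}$, \eqref{eq:Xi} and \eqref{eq:Psi} give $b\le C\kappa\rho$. Since $t_{Q'}+2T_{k+1}\le t_Q+2T_k$, this proves (b) for $Q'$, provided that $K\ge C$.
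\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:upper} and Corollary \ref{cor:times}]
In all cases $f\in\Lambda_\loc^\alpha$. By compactness, it suffices to estimate the part $\Sigma'$ of $\Sigma$ that lies in a small neighborhood of a point of $\overline\Sigma$. By Theorem \ref{thm:semi}, $\Sigma'$ lies on the graph of $\tau$. If $n=1$, Proposition \ref{prop:graph} then shows that $\Sigma'$ has at most one point. So let $n\ge2$.

By Proposition \ref{prop:graph}, after a rotation,
\[
\Sigma'=\{(y,\phi(y),g(y)):y\in E\},
\]
where $E\subset\R^{n-1}$ has small diameter, $\phi$ is Lipschitz, and $g(y):=\tau(y,\phi(y))$. Applying \eqref{eq:clean} at both points gives
\[
|g(y)-g(\tilde y)|\le C\omega_\alpha(|y-\tilde y|)\qquad\text{for }y,\tilde y\in E.
\]
The function $g$ extends to $\overline E$ with the same bound. The set $\Sigma'$ is a Lipschitz image of the graph of $g$, for the parabolic metrics. If $\alpha=1$, both statements follow from Lemma \ref{lem:sard}.

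Let $\alpha<1$. For small $\varrho$, the set $\Sigma'$ is covered by $C\varrho^{1-n}$ cylinders of radius $C\varrho$ and height $C\varrho^{1+\alpha}$. This proves the corollary. The cylinders have parabolic diameter at most $C\varrho^{(1+\alpha)/2}$, so $\cH_\pr^{2(n-1)/(1+\alpha)}(\Sigma')<\infty$. Cutting each of them into $C\varrho^{\alpha-1}$ pieces of height $\varrho^2$ gives $\cH_\pr^{n-\alpha}(\Sigma')<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $f$ and $u$ be as in Section \ref{sec:example}. For an infinite branch $(Q_k)$ of the tree, set $z:=\lim x_{Q_k}$ and $t_z:=\lim t_{Q_k}$. Then
\[
B_{r_k/2}(z)\subset B_{Q_k}\qquad\text{and}\qquad t_z\in[t_{Q_k},t_{Q_k}+T_k].
\]
By \eqref{eq:asym}, $T_k\ge r_k^2$ for large $k$. Proposition \ref{prop:cells}(b),(c) and \eqref{eq:par} then give
\[
|u-\tfrac12x_n^2|\le Cr_k^{2+\alpha}\qquad\text{in }B_{r_k/2}(z)\times[t_z-r_k^2,t_z+r_k^2].
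\]
Since $r_k/r_{k+1}=r_k^{o(1)}$, it follows that
\[
u(z+x,t_z+t)=\tfrac12x_n^2+o(|x|^2+|t|).
\]
Also $f(z)=1$, so $(z,t_z)\in\Sigma$. If $n\ge3$, all the admissible times are used in each generation. Hence the times $t_z$ fill the interval $[-h_0,-h_0+T_0]$.

It remains to bound the dimension from below. Choose a branch at random, taking at each step one of the children with equal probability. Let $\mu$ be the law of $(z,t_z)$; it is a probability measure on $\Sigma$. Put
\[
q_i:=\min\{N_i,m_i\},\qquad\beta:=\min\Big\{1,\frac{n-1}{1+\alpha}\Big\}.
\]
By construction and \eqref{eq:asym},
\[
\prod_{i<k}N_i=r_k^{1-n+o(1)},\qquad\prod_{i<k}q_i=T_k^{-\beta+o(1)}.
\]

Let $S$ be a Borel set of parabolic diameter at most $\varrho$, with $\varrho$ small. Choose $k$ and $j$ such that
\[
r_{k+1}<\varrho\le r_k,\qquad T_{j+1}<\varrho^2\le T_j.
\]
Then $j\ge k$, and $T_k=\varrho^{1+\alpha+o(1)}$, $T_j=\varrho^{2+o(1)}$. The balls of generation $k$ are at least $2r_k$ apart. So the condition $(z,t_z)\in S$ determines $Q_k$. Since $t_{Q_j}\in-h_0+T_j\mathbb Z$ and $0\le t_z-t_{Q_j}\le T_j$, it also leaves at most three values for $t_{Q_j}$.

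The difference $t_{Q_j}-t_{Q_k}$ has a unique expansion $\sum_{k\le i<j}d_iT_{i+1}$ with integer digits $0\le d_i<m_i$. Given the previous choices, the digit $d_i$ takes any prescribed value with probability at most $1/q_i$. Therefore
\[
\mu(S)\le3\prod_{i<k}N_i^{-1}\prod_{k\le i<j}q_i^{-1}=\varrho^{\,n-1+\beta(1-\alpha)+o(1)}=\varrho^{\,s(n,\alpha)+o(1)}.
\]
The mass distribution principle gives $\dim_\pr(\Sigma)\ge s(n,\alpha)$. Theorem \ref{thm:upper} gives the reverse inequality.
\end{proof}

\end{document}
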